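\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Multifractal formalism for smooth interval maps]
{Multifractal formalism for smooth interval maps:
arbitrary critical sets and analytic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a multifractal formalism for all topologically exact $C^\infty$
interval maps. No hyperbolicity is assumed, and critical points may be flat
or infinite in number. We express the Hausdorff and packing dimensions of
level sets of time averages, and of sets of generic points, in terms of
entropies and Lyapunov exponents. Where exponents accumulate at zero, the
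formula is truncated at the supremum of the dimensions of invariant measures.
For almost every topologically exact quadratic map we show that the Birkhoff
spectrum of every H\"older continuous function is real analytic in the
interior of its domain. We also prove the large deviation principle with
respect to Lebesgue measure for all topologically exact $C^\infty$ interval
maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact interval and $f\colon X\to X$ a $C^1$ map. For
$\varphi\in C(X)$ write $S_n\varphi=\sum_{i=0}^{n-1}\varphi\circ f^i$, and put
$$K_\varphi(\alpha)=\Big\{x\in X\colon\lim_{n\to\infty}\frac1nS_n\varphi(x)
=\alpha\Big\},\qquad B_\varphi(\alpha)=\dim_HK_\varphi(\alpha).$$
The function $B_\varphi$ is the {\it Birkhoff spectrum} of $\varphi$. One
would like to compute it from the invariant measures of $f$, and to know how
regular it is.

For Benedicks-Carleson quadratic maps, Chung \& Takahasi
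\cite[Theorem A]{CT14} found a formula for $B_\varphi$ and deduced its
continuity. They raised the problem of higher regularity. Arima \cite{Ari}
has recently extended the formula to topologically exact maps with H\"older
continuous derivative and non-flat critical points. This paper has two aims.
The first is to remove all assumptions on the critical set of a smooth map.
The second is to prove that, for typical quadratic maps, the spectrum is real
analytic.

All intervals are assumed to be nondegenerate, and $|\cdot|$ denotes Lebesgue
measure. We work with two conditions:
\begin{itemize}
\item[(H1)] $f$ is topologically exact: every interval in $X$ is mapped onto
$X$ by some iterate of $f$;
\item[(H2)] for every $\theta\in(0,1)$ there exists $C>0$ such that
$\sup_I|Df|\leq C(|fI|/|I|)^\theta$ for every interval $I\subset X$.
\end{itemize}
Condition (H2) holds for {\it every $C^\infty$ map}, and for every $C^1$ map
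with only non-flat critical points (Lemma \ref{smooth}).

Let $\M$ be the space of Borel probability measures on $X$ with the weak
topology, and $\M_f$ the set of invariant ones. For $\nu\in\M_f$ let $h(\nu)$
be the entropy and $\lambda(\nu)=\int\log|Df|d\nu$ the Lyapunov exponent.
Under (H1) we have $0\leq h(\nu)\leq\lambda(\nu)$. Put
$\Delta(\nu)=h(\nu)/\lambda(\nu)$, with $0/0=0$, and define
$$\bar\Delta(\mu)=\varlimsup_{\nu\to\mu}\Delta(\nu),\quad
\Delta_*=\sup_{\M_f}\Delta,\quad
\mathcal Z=\Big\{\mu\in\M_f\colon\varliminf_{\nu\to\mu}\lambda(\nu)=0\Big\}.$$
Here and below, $\nu=\mu$ is allowed in such limits. Thus $\bar\Delta$ is
upper semi-continuous. The set $\mathcal Z$ is compact and convex, and it is
empty if and only if $\lambda_{\inf}=\inf_{\M_f}\lambda$ is positive.

Let $\delta_x^n=(1/n)\sum_{i=0}^{n-1}\delta_{f^ix}$. For
$\mathcal C\subset\M_f$, let $G(\mathcal C)$ be the set of $x\in X$ such that
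all accumulation points of $\{\delta_x^n\}_n$ belong to $\mathcal C$. For
example, $G(\{\mu\})$ is the set of generic points of $\mu$. The symbol
$\dim$ stands for either the Hausdorff dimension $\dim_H$ or the packing
dimension $\dim_P$.

\begin{theorema}
Let $f$ satisfy {\rm (H1), (H2)}. For every nonempty closed set
$\mathcal C\subset\M_f$,
$$\min\{\dim G(\mathcal C),\Delta_*\}=\max_{\mathcal C}\bar\Delta.$$
If $\mathcal C\cap\mathcal Z=\emptyset$, then
$\dim G(\mathcal C)=\max_{\mathcal C}\bar\Delta$. Otherwise
$\max_{\mathcal C}\bar\Delta=\Delta_*$.
\end{theorema}

Write $\nu(\varphi)=\int\varphi d\nu$, and let $[c_\varphi,d_\varphi]$ and
$Z_\varphi$ be the images of $\M_f$ and $\mathcal Z$ under
$\nu\mapsto\nu(\varphi)$. For $\alpha\in[c_\varphi,d_\varphi]$ put
$$b_\varphi(\alpha)=\lim_{\eps\to0}\sup\{\Delta(\nu)\colon\nu\in\M_f,\
|\nu(\varphi)-\alpha|<\eps\}.$$

\begin{cor}\label{birk}
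Let $f$ satisfy {\rm (H1), (H2)}, and let $\varphi\in C(X)$,
$\alpha\in[c_\varphi,d_\varphi]$.
\begin{itemize}
\item[(a)] If $\alpha\notin Z_\varphi$, then $B_\varphi$ is continuous at
$\alpha$ and
\begin{equation}\label{formula}
\dim_HK_\varphi(\alpha)=\dim_PK_\varphi(\alpha)=b_\varphi(\alpha).
\end{equation}
\item[(b)] If $\alpha\in Z_\varphi$, then
$B_\varphi(\alpha)\geq b_\varphi(\alpha)=\Delta_*$.
\end{itemize}
Formula \eqref{formula} holds for all $\varphi$ and $\alpha$ if and only if
$\Delta_*=1$. This is the case if $\lambda_{\inf}>0$.
\end{cor}

The maps $f_ax=1-ax^2$ treated in \cite{CT14} send $[-1,1]$ onto $[1-a,1]$.
On the latter interval they are topologically mixing, hence exact
\cite[Proposition 2.34]{Rut}, and they have $\lambda_{\inf}>0$. So Corollary
\ref{birk} contains \cite[Theorem A]{CT14}. An earlier form of the formula is
due to Chung \cite{Chu}. The closest result is \cite[Theorem 1.1]{Ari}, which
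gives $\min\{B_\varphi,\Delta_*\}=b_\varphi$ when $Df$ is H\"older continuous
and all critical points are non-flat. Theorem A goes further in that it admits
arbitrary critical sets in the $C^\infty$ case, requires only $C^1$ regularity
in the non-flat case, and treats packing dimension and the sets
$G(\mathcal C)$. A plateau as in (b) is familiar for parabolic maps
\cite{JJOP}. If $\Delta_*<1$ and $\alpha\in Z_\varphi$, we do not determine
the value of $B_\varphi(\alpha)$ within $[\Delta_*,1]$.

We turn to regularity. Let $f=f_a$ act on $X=[1-a,1]$, $1<a\leq2$, and
consider the following conditions:
\begin{itemize}
\item[(H3)] $\varliminf_{n\to\infty}(1/n)\log|Df^n(f0)|>0$;
\item[(H4)] $\delta_0^n$ converges to an absolutely continuous invariant
probability measure.
\end{itemize}
Avila \& Moreira (\cite{AM1} and \cite[Theorem B]{AM2}) proved that both hold
for Lebesgue almost every non-regular parameter. In particular they hold for
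almost every $a$ satisfying (H1), and so for almost every parameter considered
in \cite{CT14}.

\begin{theoremb}
Let $f=f_a$ satisfy {\rm (H1), (H3), (H4)}. For every H\"older continuous
$\varphi$ with $c_\varphi<d_\varphi$, the Birkhoff spectrum $B_\varphi$ is
real analytic on $(c_\varphi,d_\varphi)$.
\end{theoremb}

The exceptional set of parameters does not depend on $\varphi$. Analyticity is
classical for uniformly expanding maps \cite{BS}. In the presence of a
recurrent critical point, the regularity obtained in \cite{CT14,Ari} is
continuity, and we know of no earlier analyticity theorem for $B_\varphi$. The
Lyapunov spectrum and the pressure of $-t\log|Df|$ are much better understood
\cite{GPR,IT,PR11,PR19}. That pressure can have phase transitions under (H3)
\cite{CR}, which suggests that some information on the critical orbit is
needed. We do not claim Theorem B without (H4).

Our strategy for Theorem A is to avoid diffeomorphic branches altogether.
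Condition (H2) implies that, as long as the iterates of an interval stay
short, the maximal slope of $f^n$ on it exceeds the mean slope by at most
$e^{\eps n}$. For non-flat critical points, sub-exponential bounds of this
type were obtained by Chung, Rivera-Letelier \& Takahasi \cite[Sect.3]{CRT}.
Here they come from an interpolation inequality, with a loss of order $1/r$ in
class $C^r$, as in Yomdin's theory \cite{Yom}. We then use horseshoes that are
only topological. Their branches may fold arbitrarily often, because we only
need a lower bound on the entropy and an upper bound on the exponent.

For Theorem B we prove the analyticity of the pressure of
$-t\log|Df|+q\varphi$. We use the nice couples and bad pull-backs of
Przytycki \& Rivera-Letelier \cite{PR07,PR11}. The additional observation is
that under (H4) an orbit which fails to reach large scale has the time
averages of the absolutely continuous measure, but such orbits carry almost
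no entropy. They are therefore negligible for every $q\in\mathbb R$.

The horseshoes used for Theorem A also give large deviations. Let
$F=h-\lambda$ on $\M_f$ and $F=-\infty$ on $\M\setminus\M_f$, and put
$I(\mu)=-\varlimsup_{\nu\to\mu}F(\nu)$.

\begin{theoremc}
Let $f$ satisfy {\rm (H1), (H2)}. For every open set $\mathcal G\subset\M$ and
every closed set $\mathcal K\subset\M$,
\begin{align*}
\varliminf_{n\to\infty}\frac1n\log|\{x\in X\colon\delta_x^n\in\mathcal G\}|
&\geq-\inf_{\mathcal G}I,\\
\varlimsup_{n\to\infty}\frac1n\log|\{x\in X\colon\delta_x^n\in\mathcal K\}|
&\leq-\inf_{\mathcal K}I.
\end{align*}
\end{theoremc}

This was known for exact maps with H\"older continuous derivative and non-flat
critical points \cite{CRT}, and for certain $S$-unimodal maps with a
non-recurrent flat critical point \cite{CTflat}.

In Sect.2 we construct the horseshoes. Sect.3 contains the upper estimate of
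dimensions. Sect.4 contains the lower estimate and completes the proofs of
Theorem A and Corollary \ref{birk}. Theorems B and C are proved in Sect.5 and
Sect.6.

\section{Construction of topological horseshoes}

From now on $f$ satisfies (H1), and after Lemma \ref{smooth} also (H2). Put
$L=\sup|Df|>1$. By (H1) and compactness, for each $\eta>0$ there is an integer
$M(\eta)\geq1$ such that $f^{M(\eta)}J=X$ for all intervals $J$ with
$|J|\geq\eta$. We metrize $\M$ by
$\rho(\mu,\nu)=\sup\{|\mu(\psi)-\nu(\psi)|\colon{\rm Lip}(\psi)\leq1\}$. Balls
for this metric are convex. Put
$$E_n(\mu,\eps)=\{x\in X\colon\rho(\delta_x^n,\mu)\leq\eps\}.$$

Let us check that
\begin{equation}\label{ruelle}
0\leq h(\nu)\leq\lambda(\nu)\leq\log L\quad\text{for all }\nu\in\M_f.
\end{equation}
Suppose $\nu$ is ergodic and $\lambda(\nu)<0$. For small $\sigma>0$ the
function $\psi=\log(|Df|+\sigma)$ has negative integral, so
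$\sup_nS_n\psi(x)<\infty$ for some $x$. Since $|Df(y)|\leq e^{\psi(y')}$
whenever $|y-y'|$ is small enough, all iterates of a small neighborhood of $x$
stay short. This contradicts (H1). Now \eqref{ruelle} follows from Ruelle's
inequality $h\leq\max\{\lambda,0\}$ for ergodic measures \cite{Rue} and the
ergodic decomposition.

\subsection{Maximal and mean slopes}
We call a critical point $c$ {\it non-flat} if, for some $\beta>0$, the ratio
$|Df(x)|/|x-c|^\beta$ is bounded away from $0$ and $\infty$ near $c$. This
includes the definition used in \cite{Ari,CRT}.

\begin{lemma}\label{smooth}
If $f$ is $C^\infty$, or is $C^1$ with only non-flat critical points, then
{\rm (H2)} holds.
\end{lemma}
\begin{proof}
Put $s=|fI|/|I|$. We may assume $0<s\leq1$.

In the $C^\infty$ case the assertion is a Landau-Kolmogorov inequality. Let
$r\geq2$ and $x\in I$, and take an interval $I'\subset I$ containing $x$ of
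length $\ell=s^{1/r}|I|$. The Taylor polynomial $Q$ of $f$ at $x$ of degree
$r-1$ satisfies $|Q-fx|\leq|fI|+C_r\ell^r$ on $I'$. Markov's inequality for
polynomials gives
$$|Df(x)|=|DQ(x)|\leq\frac{2r^2}{\ell}(|fI|+C_r\ell^r)
\leq2r^2(1+C_r|X|^{r-1})s^{1-1/r}.$$
It remains to take $r$ with $1-1/r\geq\theta$.

In the non-flat case the critical set is finite. So $s$ is bounded away from
$0$ unless $I$ lies in a small neighborhood of a critical point $c$. In that
case put $u=\sup_{x\in I}|x-c|$. A subinterval of $I$ of length $|I|/4$ lies
at distance at least $u/2$ from $c$. Hence
$\sup_I|Df|\leq Cu^\beta\leq C's$.
\end{proof}

\begin{lemma}\label{slope}
For every $\eps>0$ there exists $\eta>0$ such that if an interval $J$
satisfies $|f^iJ|\leq\eta$ for $0\leq i<k$ and $|f^kJ|\geq|J|$, then
$$\sup_J|Df^k|\leq e^{\eps k}\frac{|f^kJ|}{|J|}.$$
\end{lemma}
\begin{proof}
Put $s_i=|f^{i+1}J|/|f^iJ|$ and $m_i=\sup_{f^iJ}|Df|$, so that
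$0<s_i\leq m_i\leq L$. Fix $\tau\in(0,1)$ with $\tau(1+\log L)\leq\eps$. By
(H2) with $\theta=1-\tau/2$, there is $\sigma\in(0,1)$ such that
$s_i\leq\sigma$ implies $m_i\leq s_i^{1-\tau}$.

Choose $\eta$ so that $Df$ oscillates by at most $(1-e^{-\tau})\sigma$ on
intervals of length at most $\eta$. If $s_i>\sigma$, then $m_i>\sigma$, and so
$|Df|\geq e^{-\tau}m_i$ on $f^iJ$. Hence $m_i\leq e^\tau s_i$. In both cases
$$\log m_i\leq\log s_i+\tau+\tau\max\{-\log s_i,0\}.$$
Since $\sum_{i<k}\log s_i=\log(|f^kJ|/|J|)\geq0$, we have
$$\sum_{i<k}\max\{-\log s_i,0\}\leq\sum_{i<k}\max\{\log s_i,0\}\leq k\log L.$$
Summing the estimates of $\log m_i$ proves the lemma.
\end{proof}

\subsection{Branches}
An {\it $n$-branch} is a closed interval $J$ with $f^nJ=X$. We do not require
$f^n|J$ to be monotone. It is an {\it $(\eps,n)$-branch} if in addition
$$\sup_J|Df^n|\leq e^{\eps n}/|J|\quad\text{and}\quad
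\rho(\delta_x^n,\delta_y^n)\leq\eps\ \text{ for all }x,y\in J.$$

\begin{lemma}\label{branch}
Let $\eps>0$.
\begin{itemize}
\item[(a)] Every sufficiently short closed interval $J$ is an
$(\eps,n)$-branch for some $n$, and $n\to\infty$ uniformly as $|J|\to0$.
\item[(b)] Let $\eta>0$ be sufficiently small and $M=M(\eta)$. For all large
$n$, every $x\in X$ has a neighborhood $J$ in $X$ which is an
$(\eps,n)$-branch and satisfies $|f^iJ|\leq\eta$ for $0\leq i\leq n-M$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta<\min\{|X|,\eps/2\}$ be as in Lemma \ref{slope} for $\eps/2$. For a
closed interval $J$ let $k$ be the first time with $|f^kJ|\geq\eta$. Suppose
$k+M\leq n\leq k+2M$. Then $f^nJ=X$, and for $x,y\in J$,
$$|Df^n(x)|\leq L^{2M}e^{\eps k/2}|X|/|J|,\qquad
\rho(\delta_x^n,\delta_y^n)\leq\eta+2M|X|/n.$$
So $J$ is an $(\eps,n)$-branch once $n$ exceeds a constant independent of $J$.
For (a) take $n=k+M$, and note that $L^n|J|\geq|X|$.

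For (b) take $J=[x-r,x+r]\cap X$, where $r>0$ is chosen by continuity so that
$\max_{0\leq i\leq n-M}|f^iJ|=\eta$. Then $k\leq n-M$. Also $k+M>n-M$, because
$|f^{k+M}J|=|X|>\eta$.
\end{proof}

If $J$ is an $n$-branch and $J'$ an $n'$-branch, the intermediate value
theorem gives a closed interval $J*J'\subset J$ with $f^n(J*J')=J'$. It is an
$(n+n')$-branch, which we call a {\it concatenation}. Longer concatenations
are formed from left to right.

\subsection{Measures on horseshoes}

\begin{lemma}\label{horse}
Let $J_1,\ldots,J_N$ be pairwise disjoint $n$-branches, $t>0$ and
$\psi\in C(X)$. Let $a_i>0$ satisfy $a_i|Df^n|^t\leq e^{S_n\psi}$ on $J_i$.
There exists $\nu\in\M_f$ in the closed convex hull of
$\{\delta_x^n\colon x\in\bigcup_iJ_i\}$ such that
$$\log\sum_ia_i\leq n\big(h(\nu)-t\lambda(\nu)+\nu(\psi)\big).$$
\end{lemma}
\begin{proof}
Put $A=\sum_ia_i$ and $p_i=a_i/A$. On the compact set
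$\bigcap_{j\geq0}f^{-nj}(\bigcup_iJ_i)$, the itinerary map is a continuous
semi-conjugacy from $f^n$ onto the full shift on $N$ symbols. Hence the
Bernoulli measure with weights $p_i$ lifts to an $f^n$-invariant probability
measure $m$. The measure $\nu=\int\delta_x^ndm(x)$ is $f$-invariant, and
\begin{align*}
nh(\nu)=h_{f^n}(m)&\geq-\sum_ip_i\log p_i=\log A-\sum_im(J_i)\log a_i\\
&\geq\log A+\int(t\log|Df^n|-S_n\psi)dm.
\end{align*}
The last integral equals $n(t\lambda(\nu)-\nu(\psi))$.
\end{proof}

\section{Upper estimate of dimensions}

The upper estimates in Theorems A and C both come from the next proposition.

\begin{prop}\label{upper}
Let $\mu\in\M$ and $\eps,s>0$. Let $\mathcal J$ be a nonempty finite family of
pairwise disjoint $(\eps,n)$-branches, each meeting $E_n(\mu,\eps)$. There
exists $\nu\in\M_f$ with $\rho(\nu,\mu)\leq2\eps$ and
$$\sum_{J\in\mathcal J}|J|^s\leq
\exp\big[n(h(\nu)-s\lambda(\nu)+s\eps)\big].$$
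\end{prop}

We first deduce that, for a nonempty closed set $\mathcal C\subset\M_f$,
\begin{equation}\label{updim}
\dim_PG(\mathcal C)\leq\max_{\mathcal C}\bar\Delta
\quad\text{if }\mathcal C\cap\mathcal Z=\emptyset.
\end{equation}
Let $s>s'>\max_{\mathcal C}\bar\Delta$. By compactness there are
$r,\lambda_0>0$ such that every $\nu\in\M_f$ within distance $r$ of
$\mathcal C$ satisfies $\lambda(\nu)\geq\lambda_0$ and
$h(\nu)\leq s'\lambda(\nu)$. Choose $\eps\in(0,r/2)$ with
$\gamma=(s-s')\lambda_0-s\eps>0$. Cover $\mathcal C$ by open $\eps$-balls with
centers $\mu_1,\ldots,\mu_l\in\mathcal C$. Then
$$G(\mathcal C)\subset\bigcup_k\Gamma_k,\quad\text{where}\quad
\Gamma_k=\bigcap_{n\geq k}\bigcup_{j=1}^lE_n(\mu_j,\eps).$$
Fix $k$, and consider $N$ pairwise disjoint closed intervals in $X$ of length
$u$, each meeting $\Gamma_k$. If $u$ is small, then by Lemma \ref{branch}(a)
each is an $(\eps,n)$-branch for some $n\geq k$, and so it meets some
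$E_n(\mu_j,\eps)$. Group the intervals according to $(n,j)$. Proposition
\ref{upper} gives
$$Nu^s\leq l\sum_{n\geq1}e^{-\gamma n}.$$
Hence the upper box dimension of $\Gamma_k$ is at most $s$. Packing dimension
is countably stable and bounded by upper box dimension, so \eqref{updim}
follows.

\begin{proof}[Proof of Proposition \ref{upper}]
Apply Lemma \ref{horse} with $t=s$, $\psi=0$ and weights
$(e^{-\eps n}|J|)^s$. All the measures $\delta_x^n$ with
$x\in J\in\mathcal J$ lie in the closed $2\eps$-ball about $\mu$, which is
convex.
\end{proof}

\section{Lower estimate and continuity of the spectrum}

\begin{prop}\label{lower}
For every $\mu\in\M_f$ we have $\dim_HG(\{\mu\})\geq\bar\Delta(\mu)$.
\end{prop}

Let us complete the proof of Theorem A with the help of this proposition. It
gives $\dim G(\mathcal C)\geq\max_{\mathcal C}\bar\Delta$. If
$\mathcal C\cap\mathcal Z=\emptyset$, then equality holds by \eqref{updim},
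and the common value is at most $\Delta_*$.

It remains to show that $\bar\Delta(\mu)=\Delta_*$ for $\mu\in\mathcal Z$.
Take $\nu_k\to\mu$ with $\lambda(\nu_k)\to0$, and $u_k\in(0,1)$ with $u_k\to0$
and $\lambda(\nu_k)/u_k\to0$. For any $\xi\in\M_f$ with $\lambda(\xi)>0$, the
measures $\xi_k=(1-u_k)\nu_k+u_k\xi$ converge to $\mu$, and
$$\Delta(\xi_k)\geq\frac{u_kh(\xi)}{u_k\lambda(\xi)+\lambda(\nu_k)}
\longrightarrow\Delta(\xi).$$
Hence $\bar\Delta(\mu)=\Delta_*$, and Theorem A follows. \qed

\subsection{Horseshoes near a given measure}

\begin{lemma}\label{katok}
Let $\nu\in\M_f$ and $\eps>0$. For all large $n$ there is a finite family of
at least $e^{n(h(\nu)-\eps)}$ pairwise disjoint $n$-branches which are
contained in $E_n(\nu,\eps)$ and on which
$|Df^n|\leq e^{n(\lambda(\nu)+\eps)}$.
\end{lemma}
\begin{proof}
For small $\sigma>0$ the continuous function $\psi=\log(|Df|+\sigma)$
satisfies $\nu(\psi)<\lambda(\nu)+\eps$. So the derivative bound holds on
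$E_n(\nu,\eps')$ for some $\eps'>0$ independent of $n$. As $\eps$ is
arbitrary, it suffices to prove the other assertions.

Suppose $\nu$ is ergodic. By \cite[Proposition 2.1]{PS}, a version of Katok's
entropy formula, there is $\gamma>0$ such that for all large $n$ the set
$E_n(\nu,\eps/2)$ contains an $(n,\gamma)$-separated set with at least
$e^{n(h(\nu)-\eps/2)}$ points. Use Lemma \ref{branch}(b) with $\eta<\gamma/2$
to put an $(\eps/4,n+M)$-branch around each of these points. The branches are
pairwise disjoint. For large $n$ they lie in $E_{n+M}(\nu,\eps)$, and their
number is at least $e^{(n+M)(h(\nu)-\eps)}$.

In general, the ergodic decomposition gives a finite convex combination
$\sum_ju_j\nu_j$ of ergodic measures, with $u_j>0$, which is within $\eps/3$
of $\nu$ and has entropy greater than $h(\nu)-\eps/3$. Write $n=\sum_jn_j$
with $n_j/n\to u_j$. Take the families for $(\nu_j,\eps/3,n_j)$, and
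concatenate one member of each in all possible ways.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We use a Moran construction, as in \cite{CT14,Ari}. We may assume
$\bar\Delta(\mu)>0$. Let $0<s<\bar\Delta(\mu)$. There are measures $\nu$
arbitrarily near $\mu$ with $h(\nu)>s\lambda(\nu)>0$. So for each $k\geq1$,
Lemma \ref{katok} gives a family $\mathcal H_k$ of $N_k\geq2$ pairwise
disjoint $n_k$-branches in $E_{n_k}(\mu,1/k)$ on which
$|Df^{n_k}|\leq N_k^{1/s}$.

Choose $1\geq g_1\geq g_2\geq\cdots>0$ so that distinct members of
$\mathcal H_k$ are at distance at least $g_k$. Choose a nondecreasing sequence
$k(j)\to\infty$ so slowly that
\begin{equation}\label{slow}
n_{k(j)}+\log(1/g_{k(j)})=o(j).
\end{equation}
Put $\tau_j=\sum_{i\leq j}n_{k(i)}$ and $Q_j=\prod_{i\leq j}N_{k(i)}$. The
intervals of level $1$ are the members of $\mathcal H_{k(1)}$. Those of level
$j+1$ are the $J*J'$ with $J$ of level $j$ and $J'\in\mathcal H_{k(j+1)}$.
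Level $j$ consists of $Q_j$ pairwise disjoint $\tau_j$-branches, on each of
which $|Df^{\tau_j}|\leq Q_j^{1/s}$. Let $\Gamma$ be the compact set of points
which belong to an interval of every level.

For $x\in\Gamma$ we have
$\rho(\delta_x^{\tau_j},\mu)\leq\tau_j^{-1}\sum_{i\leq j}n_{k(i)}/k(i)\to0$.
By \eqref{slow}, $\tau_{j+1}/\tau_j\to1$. Hence $\Gamma\subset G(\{\mu\})$.

Take a probability measure $m$ on $\Gamma$ which gives mass $1/Q_j$ to each
interval of level $j$. By the derivative bound, distinct intervals of level
$j$ are at distance at least $r_j=g_{k(j)}Q_{j-1}^{-1/s}$. This sequence is
decreasing, and $r_j\leq2^{-(j-1)/s}$. If $U$ is an interval with
$r_{j+1}\leq|U|<r_j$, then $j=O(\log(1/|U|))$, and so by \eqref{slow},
$$m(U)\leq1/Q_j=(r_{j+1}/g_{k(j+1)})^s\leq|U|^{s-o(1)}
\quad\text{as }|U|\to0.$$
The Mass Distribution Principle gives $\dim_H\Gamma\geq s$.
\end{proof}

\subsection{Proof of Corollary \ref{birk}}
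For $\mathcal C=\{\mu\in\M_f\colon\mu(\varphi)=\alpha\}$, compactness gives
$G(\mathcal C)=K_\varphi(\alpha)$ and
$\max_{\mathcal C}\bar\Delta=b_\varphi(\alpha)$. So Theorem A yields (b) and
the formula in (a), and also \eqref{formula} for all $\alpha$ if $\Delta_*=1$.
For $\varphi=0$, \eqref{formula} reads $1=\Delta_*$. This proves the last two
assertions of the corollary.

Since $Z_\varphi$ is closed and $b_\varphi$ is upper semi-continuous, it is
left to prove that $b_\varphi$ is lower semi-continuous at
$\alpha\notin Z_\varphi$. As in \cite{CT14}, we mix with an extremal measure.
Take $\nu_k$ with $\nu_k(\varphi)\to\alpha$ and
$\Delta(\nu_k)\to b_\varphi(\alpha)$. There is $\lambda_0>0$ with
$\lambda(\nu_k)\geq\lambda_0$ for large $k$. Write
$\alpha'\in[c_\varphi,d_\varphi]$ as $(1-u)\alpha+u\xi(\varphi)$, where
$\xi\in\M_f$, $\xi(\varphi)\in\{c_\varphi,d_\varphi\}$, $u\in[0,1]$, and
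$u\to0$ as $\alpha'\to\alpha$. The measures $(1-u)\nu_k+u\xi$ show that
$$b_\varphi(\alpha')\geq
\frac{(1-u)\lambda_0}{(1-u)\lambda_0+u\log L}\,b_\varphi(\alpha).$$
The right-hand side tends to $b_\varphi(\alpha)$ as $\alpha'\to\alpha$. \qed

\section{Analyticity of the spectrum}

In this section $f$ and $\varphi$ are as in Theorem B, and $\mu$ is the
measure in (H4). We use the following known facts.
\begin{itemize}
\item Condition (H3) implies $\lambda_{\inf}>0$ \cite{NS,BK}.
\item We have $h(\mu)=\lambda(\mu)$, and the support of $\mu$ contains an
interval \cite{Kel,Led}. By (H1) this support is $X$.
\item (Koebe Principle \cite[Chapter IV.1]{dMvS}.) If $f^n$ is a
diffeomorphism on an interval $J'\supset J$, and both components of
$f^n(J'\setminus J)$ have length at least $\kappa|f^nJ|$, then
$|Df^n(x)|/|Df^n(y)|\leq(1+1/\kappa)^2$ for $x,y\in J$.
\end{itemize}
Define
$$P(t,q)=\sup\{h(\nu)-t\lambda(\nu)+q\nu(\varphi)\colon\nu\in\M_f\}.$$
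This function is convex and Lipschitz. The supremum does not change if it is
restricted to ergodic measures.

\begin{prop}\label{pressure}
The function $P$ is real analytic on a neighborhood of $(0,1]\times\mathbb R$,
and $\partial_q^2P>0$ on $(0,1]\times\mathbb R$.
\end{prop}

We first derive Theorem B, by an implicit function argument as in \cite{BS}.
Put $H_t(\alpha)=\sup\{h(\nu)-t\lambda(\nu)\colon\nu(\varphi)=\alpha\}$. This
is bounded and concave in $\alpha$, and
$P(t,q)=\sup_\alpha(H_t(\alpha)+q\alpha)$. So at each
$\alpha\in(c_\varphi,d_\varphi)$ the function $H_t$ is continuous and has a
supporting line, whence
\begin{equation}\label{legendre}
H_t(\alpha)=\min_{q\in\mathbb R}(P(t,q)-q\alpha).
\end{equation}
Since $\lambda_{\inf}\leq\lambda\leq\log L$, the function
$t\mapsto H_t(\alpha)$ is strictly decreasing, and its zero is
$t(\alpha)=\sup\{\Delta(\nu)\colon\nu(\varphi)=\alpha\}\leq b_\varphi(\alpha)$.
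If $t>t(\alpha)$, then $H_t<0$ near $\alpha$, and so $b_\varphi(\alpha)\leq t$.
By Corollary \ref{birk}, $t(\alpha)=B_\varphi(\alpha)$. Mixing $\mu$ with a
measure of mean $c_\varphi$ or $d_\varphi$ shows that $t(\alpha)\in(0,1]$.

Fix $\alpha_0\in(c_\varphi,d_\varphi)$, put $t_0=t(\alpha_0)$, and let $q_0$
attain the minimum in \eqref{legendre}. Then $(t_0,q_0,\alpha_0)$ solves
$$P(t,q)-q\alpha=0,\qquad\partial_qP(t,q)-\alpha=0.$$
The Jacobian with respect to $(t,q)$ at this point is
$\partial_tP\cdot\partial_q^2P$. It is nonzero because
$\partial_tP\leq-\lambda_{\inf}$. Hence the system has a solution $(t,q)$
depending analytically on $\alpha$ near $\alpha_0$. By convexity in $q$ and
\eqref{legendre}, this solution satisfies $H_t(\alpha)=0$. So
$t=B_\varphi(\alpha)$, and Theorem B follows. \qed

\medskip
The remainder of this section proves Proposition \ref{pressure}.

\subsection{Preliminary estimates}
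Fix $\chi\in(0,\lambda_{\inf})$.

\begin{lemma}\label{shrink}
There exists $C_1>0$ such that if an interval $J\subset X$ satisfies
$|f^nJ|<|X|$, then $|J|\leq C_1e^{-\chi n}$ and
$|S_n\varphi(x)-S_n\varphi(y)|\leq C_1$ for all $x,y\in J$.
\end{lemma}
\begin{proof}
We may assume $J$ is closed. Put $\eps=\lambda_{\inf}-\chi$. If $J$ is short,
it is an $(\eps,m)$-branch for some $m$, and necessarily $m>n$. It contains a
fixed point $x$ of $f^m$, and
$$e^{m\lambda_{\inf}}\leq|Df^m(x)|\leq e^{\eps m}/|J|.$$
So $|J|\leq e^{-\chi n}$. If $J$ is not short, then $n$ is bounded by (H1).
This proves the first bound. Applying it to each $f^iJ$ and using the H\"older
continuity of $\varphi$ gives the second.
\end{proof}

An {\it $n$-cylinder} is a nonempty set of points of $X$ having the same
itinerary at times $0,\ldots,n-1$ with respect to $\{x<0\}$, $\{x\geq0\}$. It
is connected, and $f^n$ is injective on it. By Lemma \ref{shrink} its length
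is $O(e^{-\chi n})$. Given $t>0$ and $q\in\mathbb R$, write $P=P(t,q)$ and
$$w_n=|Df^n|^{-t}e^{qS_n\varphi},\qquad
\Sigma_n(A)=\sum_\omega\sup_{\omega\cap A}w_n,$$
where $\omega$ runs over the $n$-cylinders meeting $A$. Below, $C$ and $c$
denote positive constants which may depend on $t$, $q$ and the chosen
neighborhoods of $0$, but not on the number of iterations.

\begin{lemma}\label{kraft}
If $\{J_i\}$ are pairwise disjoint and each $J_i$ is an $n_i$-branch, then
$\sum_ie^{-n_iP}\inf_{J_i}w_{n_i}\leq1$.
\end{lemma}
\begin{proof}
We may assume the family is finite. Let $S$ be the sum. The concatenations of
$k$ members of the family are pairwise disjoint. Expand $S^k$, and group its
terms according to the total time of the corresponding concatenation. By Lemma
\ref{horse} with $\psi=q\varphi$, each group contributes at most $1$. Hence
$S^k\leq1+k\max_in_i$ for all $k$, and so $S\leq1$.
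\end{proof}

Let $V=(-v,v)$ have closure in the interior of $X$. Put $V'=(-v/2,v/2)$ and
$$A_m=\{x\in X\colon f^ix\notin V\text{ for }0\leq i<m\}.$$

\begin{lemma}\label{avoid}
$\varlimsup_{m\to\infty}(1/m)\log\Sigma_m(A_m)<P$.
\end{lemma}
\begin{proof}
The numbers $\Sigma_m(A_m)$ are finite and form a submultiplicative sequence.
So it suffices to prove $\sum_me^{-mP}\Sigma_m(A_m)<\infty$.

By (H1) there is $r>0$ such that every interval of length at least $v/2$, and
every forward image of it, is longer than $2r$. Also by (H1), every interval
contains a closed interval on which the first entry time to $V'$ is finite and
constant. Fix a finite family $\mathcal I$ of such closed intervals, so that
every interval of length $r$ contains one of them. Fix $M$ with $f^MU=X$ for
all $U\in\mathcal I$.

For each $m\geq1$ and each $m$-cylinder $\omega$ meeting $A_m$, choose
$x\in\omega\cap A_m$ with $w_m(x)\geq\frac12\sup_{\omega\cap A_m}w_m$. Let $J$
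be the component of $\{y\in X\colon|f^my-f^mx|\leq r\}$ containing $x$. Then
$|f^iJ|<v/2$ for $i\leq m$. Hence $f^iJ\cap V'=\emptyset$ for $i<m$, and
$J\subset\omega$. One endpoint of $J$ is interior to $X$, so $|f^mJ|\geq r$.
Choose a closed interval $J_{m,\omega}\subset J$ with
$f^mJ_{m,\omega}\in\mathcal I$. It is an $(m+M)$-branch. Since $\log|Df|$ is
Lipschitz outside $V'$ and $w_M$ is bounded away from $0$, Lemma \ref{shrink}
gives
$$\inf_{J_{m,\omega}}w_{m+M}\geq c\,w_m(x).$$
The intervals $J_{m,\omega}$ which correspond to the same $U\in\mathcal I$ are
pairwise disjoint. Indeed, for equal $m$ they lie in different cylinders, and
for different $m$ they have different first entry times to $V'$. Applying
Lemma \ref{kraft} for each $U$ proves the convergence of the series.
\end{proof}

\subsection{Construction of an induced map}
Fix $(t_0,q_0)\in(0,1]\times\mathbb R$, and $\eps>0$ with
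$(1+|q_0|)\eps<t_0\chi$. Put
$$P_*=P_*(t,q)=q\mu(\varphi)-t\chi+(1+|q|)\eps.$$
Since $h(\mu)=\lambda(\mu)$ and $t_0\leq1$, we have
$P(t_0,q_0)\geq q_0\mu(\varphi)>P_*(t_0,q_0)$. From now on $(t,q)$ lies in a
neighborhood of $(t_0,q_0)$ on which
\begin{equation}\label{gap}
t>0\quad\text{and}\quad P_*<P.
\end{equation}
By (H4) we can choose $N$ such that
\begin{equation}\label{N}
2\sum_{l\geq N}e^{-\eps l}\leq1,\qquad
|S_l\varphi(0)-l\mu(\varphi)|+C_1\leq\eps l\ \text{ for all }l\geq N.
\end{equation}

By (H4) the critical point is recurrent and not periodic, and by (H1) periodic
points are dense. Take a periodic orbit passing very close to $0$. Let $z$ be
its distance to $0$, and put $\hat V=(-z,z)$. We arrange that $[-z,z]$ lies in
the interior of $X$ and that the first return time $l_0$ of $0$ to $\hat V$ is
at least $N$.

A {\it pull-back of order $n$} is a component of $f^{-n}\hat V$ in
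$\mathbb R$. We write $\hat W_n(x)$ for the one containing $x$. The orbits of
$\pm z$ avoid $\hat V$, so a pull-back which meets $\hat V$ is contained in
$\hat V$. Put $V=\hat W_{l_0}(0)=(-v,v)$. We have $v<z$, for otherwise
$f^{l_0}\hat V\subset\hat V$, against (H1). For $1\leq i<l_0$, the set $f^iV$
lies in a pull-back containing $f^i0\notin\hat V$, and so is disjoint from
$\hat V$. Also $f^{l_0}(\pm v)\in\partial\hat V$. Therefore
$f^i(\pm v)\notin\hat V$ for all $i\geq1$, and
\begin{equation}\label{nice}
\text{a pull-back of positive order which meets $V$ is contained in $V$.}
\end{equation}

We call $n\geq1$ a {\it good time} of $x\in V$ if $f^nx\in V$ and $f^n$ maps
$\hat W_n(x)$ diffeomorphically onto $\hat V$. The second condition means that
$0\notin\hat W_{n-i}(f^ix)$ for $0\leq i<n$. For a good time $n$, let
$W=W_n(x)$ be the component of $f^{-n}V$ containing $x$, and put $R(W)=n$.
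Two properties follow from \eqref{nice}.
\begin{itemize}
\item If $k$ is a good time of $x$ and $n>k$, then $n$ is a good time of $x$
if and only if $n-k$ is a good time of $f^kx$.
\item All points of $W_n(x)$ have the same good times up to $n$. Indeed, if
$k<n$ is a good time of $y\in W_n(x)$, then
$f^kW_n(x)\subset\hat W_{n-k}(f^ky)\subset V$, and so $W_n(x)\subset W_k(y)$.
\end{itemize}
Let $\mathcal W_k$ be the family of the intervals $W_n(x)$ for which $n$ is
the $k$-th good time of $x$. Its members are pairwise disjoint, and their
closures lie in $V$. Define the induced map $T$ by $T=f^{R(W)}$ on
$W\in\mathcal W_1$. Then $\mathcal W_k$ is the family of the domains of the
branches of $T^k$, each of which is mapped onto $V$. By the Koebe Principle
and Lemma \ref{shrink},
\begin{equation}\label{dist}
\sup_Ww_{R(W)}\leq C\inf_Ww_{R(W)}\quad\text{for all }
W\in\textstyle\bigcup_k\mathcal W_k.
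\end{equation}

Let $G_n$ be the set of $x\in V$ for which $n$ is a good time. For $n\geq0$
let $Y_n$ be the set of $x\in V\cap f^{-n}V$ which have no good time in
$[1,n]$.

\begin{lemma}\label{bad}
The set $Y_n$ meets at most $e^{\eps n}$ $n$-cylinders, and
$|S_n\varphi-n\mu(\varphi)|\leq\eps n$ on $Y_n$.
\end{lemma}
\begin{proof}
Let $x\in Y_n$ and $n_0=n$. Suppose $n_j>0$ and $f^{n_j}x\in V$. As $n_j$ is
not a good time, there is a largest $i\in[0,n_j)$ with
$0\in\hat W_{n_j-i}(f^ix)$. Call it $n_{j+1}$. By \eqref{nice} this pull-back
lies in $V$, so $f^{n_{j+1}}x\in V$. We continue until we reach $0$.

This cuts $[0,n)$ into blocks $[n_{j+1},n_j)$. Let $l$ be the length of such a
block, and put $y=f^{n_{j+1}}x$. The points $y$ and $0$ lie in the same
pull-back of order $l$, so $l\geq N$. Lemma \ref{shrink} and \eqref{N} give
$|S_l\varphi(y)-l\mu(\varphi)|\leq\eps l$. Summing over the blocks proves the
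second assertion.

For $0<i<l$, the points $f^iy$ and $f^i0$ lie in a pull-back which does not
contain $0$. So the $n$-cylinder of $x$ is determined by the lengths of the
blocks and one sign for each block. The number $a_n$ of such data satisfies
$a_0=1$ and $a_n=2\sum_{N\leq l\leq n}a_{n-l}$. By \eqref{N} and induction,
$a_n\leq e^{\eps n}$.
\end{proof}

\subsection{Inducing time estimates}
The next two lemmas say that long branches of $T$ have exponentially small
weight, and that $T$ captures the full pressure.

\begin{lemma}\label{tail}
We have
$$\varlimsup_{n\to\infty}\frac1n\log
\sum_{W\in\mathcal W_1,\ R(W)=n}\sup_Ww_n<P.$$
\end{lemma}
\begin{proof}
Let $u_n$ be the smallest $u\geq1$ such that for each $1\leq j\leq n+2$, one
of the points $f^j0,\ldots,f^{j+u-1}0$ lies in $V'$. Take a continuous
function $g\geq0$ supported in $V'$ with $\mu(g)>0$. By (H4),
$S_ng(0)=n\mu(g)+o(n)$. It follows that $u_n=o(n)$.

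For each $W$ in the sum choose $x\in W$. By \eqref{dist} it is enough to
estimate the sum of the numbers $w_n(x)$. Let $k$ be the last time before $n$
with $f^kx\in V$, and put $m=n-k-1$, $y=f^{k+1}x$. Then $x\in Y_k$ and
$y\in A_m$. An $n$-cylinder contains at most one of the intervals $W$. Hence
$W$ is determined by $k$, the $(k+1)$-cylinder of $x$ and the $m$-cylinder of
$y$. By Lemma \ref{bad} there are at most $2e^{\eps k}$ possibilities for the
$(k+1)$-cylinder.

\smallskip
\noindent{\it Case I: $m<u_n$.} The number of such $W$ is at most
$e^{\eps n+O(u_n)}$. The Koebe Principle and Lemma \ref{shrink} give
$|Df^n(x)|\geq c/|W|\geq ce^{\chi n}$. Lemma \ref{bad} gives
$|S_n\varphi(x)-n\mu(\varphi)|\leq\eps n+O(u_n)$. The contribution of this
case is at most $e^{nP_*+o(n)}$.

\smallskip
\noindent{\it Case II: $m\geq u_n$.} Let $1\leq j\leq n+2$. For some $i<u_n$
we have $f^{j+i}0\in V'$, whereas $f^iy\notin V$. Hence
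$$|y-f^j0|\geq r_n:=(v/2)L^{-u_n}.$$
So $(y-r_n,y+r_n)$ contains no critical value of $f^{k+1}$. As
$\partial X=\{f0,f^20\}$, it contains no point of $f^{k+1}(\partial X)$
either. It is therefore the diffeomorphic image under $f^{k+1}$ of an interval
$J\subset X$ containing $x$. This interval lies in a $(k+1)$-cylinder, so
$|J|\leq Ce^{-\chi k}$. The Koebe Principle, applied to the preimage of the
middle half, gives
$$|Df^{k+1}(x)|\geq\frac{r_n}{9|J|}\geq e^{\chi k-o(n)}.$$
Now use $w_n(x)=w_{k+1}(x)w_m(y)$ and Lemma \ref{bad}. The contribution of
this case is at most
$$e^{o(n)}\sum_{k+m=n-1}e^{kP_*}\Sigma_m(A_m).$$

The lemma follows from \eqref{gap} and Lemma \ref{avoid}.
\end{proof}

\begin{lemma}\label{full}
We have $\varlimsup_{n\to\infty}(1/n)\log\Sigma_n(G_n)\geq P$. In particular,
$\mathcal W_1\neq\emptyset$.
\end{lemma}
\begin{proof}
Put $Y_n'=\{x\in Y_n\colon|Df^n(x)|\geq e^{\chi n}\}$. Lemma \ref{bad} gives
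$\Sigma_n(Y_n')\leq e^{nP_*}$. Suppose the assertion fails. By \eqref{gap} and
Lemma \ref{avoid}, there is then $p<P$ with
$$\Sigma_n(A_n\cup G_n\cup Y_n')\leq Ce^{np}\quad\text{for all large }n.$$
Take $p'\in(p,P)$ and an ergodic $\nu$ with
$h(\nu)-t\lambda(\nu)+q\nu(\varphi)>p'$. Let $\omega_n(x)$ be the $n$-cylinder
of $x$. The lengths of cylinders tend to $0$, so the theorems of
Shannon-McMillan-Breiman and Birkhoff give, for $\nu$-a.e.\ $x$ and all large
$n$,
$$\nu(\omega_n(x))\leq e^{-np'}w_n(x),\qquad|Df^n(x)|\geq e^{\chi n}.$$
The points of $A_n\cup G_n\cup Y_n$ which satisfy both inequalities form a set
of measure at most $Ce^{-n(p'-p)}$. By the Borel-Cantelli lemma, almost every
point belongs to only finitely many of the sets $A_n\cup G_n\cup Y_n$. Choose
an orbit all of whose points have this property.

This orbit visits $V$ infinitely often, and each of its points in $V$ has only
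finitely many good times. Take one such point and move it forward to its last
good time, if it has any. We obtain a point of the orbit in $V$ with no good
time. It belongs to $Y_n$ for infinitely many $n$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pressure}}
Put $P_0=P(t_0,q_0)$ and
$$\Lambda_k(t,q,p)=\sum_{W\in\mathcal W_k}e^{-pR(W)}\sup_Ww_{R(W)},\qquad
\Pi(t,q,p)=\lim_{k\to\infty}\frac1k\log\Lambda_k(t,q,p).$$
On the set where all its iterates are defined, we identify $T$ with the full
shift over the alphabet $\mathcal W_1$, and regard $R$ as a function of the
first symbol. Then $\Pi$ is the pressure of the potential
$$-t\log|DT|+qS_R\varphi-pR.$$
By the Koebe Principle and Lemma \ref{shrink}, each of the functions
$\log|DT|$, $S_R\varphi$ and $R$ is $O(R)$ in absolute value, and oscillates
by at most $C\vartheta^k$ on members of $\mathcal W_k$, for some
$\vartheta\in(0,1)$ and all $k\geq1$.

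Consider the transfer operator of this potential on the space of bounded
$\vartheta$-H\"older functions on the shift. It is a sum over
$W\in\mathcal W_1$ of operators which are entire in $(t,q,p)$. Given
$\delta>0$, on a small complex neighborhood of $(t_0,q_0,P_0)$ the term
indexed by $W$ has norm at most $Ce^{(\delta-P_0)R(W)}\sup_Ww_{R(W)}$, where
$w$ is taken at $(t_0,q_0)$. By Lemma \ref{tail}, the sum is holomorphic near
$(t_0,q_0,P_0)$.

We use the Ruelle-Perron-Frobenius theorem for summable H\"older potentials on
a full shift with at most countably many symbols \cite[Chapter 2]{MU}. For
real parameters it says that $e^\Pi$ is a simple eigenvalue, that the rest of
the spectrum lies in a smaller disc, and that there is an invariant Gibbs
measure $m$, which has full support. By analytic perturbation theory, $\Pi$ is
real analytic near $(t_0,q_0,P_0)$. Its first and second derivatives in a
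given direction are the mean and the asymptotic variance, with respect to $m$,
of the corresponding perturbation of the potential. In particular,
$\partial_p\Pi=-\int Rdm<0$.

We claim that
\begin{equation}\label{zero}
\Pi(t,q,P(t,q))=0\quad\text{for $(t,q)$ near $(t_0,q_0)$.}
\end{equation}
Each $W\in\mathcal W_k$ contains a closed interval which $T^k$ maps onto the
closure of $V'$. This interval is an $(R(W)+M(v))$-branch. Lemma \ref{kraft}
and \eqref{dist} show that $\Lambda_k(t,q,P)$ is bounded in $k$. So
$\Pi(t,q,P)\leq0$. If the inequality were strict, then $\Pi(t,q,p)<0$ for some
$p<P$, and
$$\sum_ne^{-pn}\Sigma_n(G_n)\leq\sum_k\Lambda_k(t,q,p)<\infty.$$
This contradicts Lemma \ref{full}, and \eqref{zero} follows. By the implicit
function theorem, $P$ is analytic near $(t_0,q_0)$. As $(t_0,q_0)$ was
arbitrary, the first assertion of the proposition holds.

By convexity, $\partial_q^2P\geq0$. Suppose $\partial_q^2P(t_0,q_0)=0$. Put
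$\alpha=\partial_qP(t_0,q_0)$, $\psi=S_R\varphi-\alpha R$ and
$g(u)=\Pi(t_0,q_0+u,P_0+\alpha u)$. By \eqref{zero}, $g(u)=O(u^3)$. So the
mean and the asymptotic variance of $\psi$ vanish for the Gibbs measure $m$ at
$(t_0,q_0,P_0)$.

Let $\mathcal L$ be the normalized transfer operator of $m$. By Lemma
\ref{tail}, $\mathcal L\psi$ is bounded and H\"older. By the spectral gap, so
is $U=\sum_{k\geq1}\mathcal L^k\psi$. We have
$\mathcal L(\psi+U-U\circ T)=0$, and therefore the asymptotic variance equals
$\int(\psi+U-U\circ T)^2dm$. Since $m$ has full support, $\psi=U\circ T-U$
everywhere on the shift. Thus $g$ vanishes near $0$, and so
$P(t_0,q_0+u)=P_0+\alpha u$ for small $u$.

The function $P(t_0,\cdot)$ is analytic on $\mathbb R$, so it is affine. But
$P(t_0,q)/q$ tends to $d_\varphi$ as $q\to\infty$ and to $c_\varphi$ as
$q\to-\infty$. This contradicts $c_\varphi<d_\varphi$. \qed

\section{Large deviation principle}

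We return to a map satisfying (H1), (H2) and prove Theorem C.

Let $\nu\in\mathcal G\cap\M_f$, and let $\eps$ be so small that the closed
$\eps$-ball about $\nu$ lies in $\mathcal G$. Each branch in Lemma \ref{katok}
has length at least $|X|e^{-n(\lambda(\nu)+\eps)}$. So for large $n$,
$$|\{x\in X\colon\delta_x^n\in\mathcal G\}|\geq|X|e^{n(F(\nu)-2\eps)}.$$
Since $\mathcal G$ is open, $\sup_{\mathcal G}F=-\inf_{\mathcal G}I$. The
lower bound follows.

For the upper bound, let $\mu\in\M$ and $\eps>0$. By Lemma \ref{branch}(b),
for large $n$ the compact set $E_n(\mu,\eps)$ is covered by finitely many
$(\eps,n)$-branches which meet it. Take a minimal subcover, and number its
members from left to right. Those with odd numbers are pairwise disjoint, and
so are those with even numbers. Proposition \ref{upper} with $s=1$ gives
$$|E_n(\mu,\eps)|\leq2\exp\Big[n\Big(\eps+
\sup_{\rho(\nu,\mu)\leq2\eps}F(\nu)\Big)\Big].$$
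Let $\beta>-\inf_{\mathcal K}I$. For each $\mu\in\mathcal K$ we can choose
$\eps$ so that the right-hand side is at most $2e^{\beta n}$. Finitely many of
the corresponding open $\eps$-balls cover $\mathcal K$. Hence the upper limit
in Theorem C is at most $\beta$, and the upper bound follows. \qed

\end{document}
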